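\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\oM}{\overline M}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Radial blowup in the Keller--Segel model]{Classification of radial blowup\\ in the parabolic-elliptic Keller--Segel model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite time singularities of radial, finite mass solutions of the parabolic-elliptic Keller--Segel model in dimensions $d\ge3$, with no monotonicity assumption. For $3\le d\le 9$, either the blowup is of type I and asymptotically self-similar, or a Dirac mass is created by finitely many concentric shells with explicit profiles and speeds. For $d\ge10$, the only further possibility is the concentration of a regular steady state. We also show that any number of shells, with any masses, does occur.
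\end{abstract}

\maketitle

\section{Statement of the problem}

We study the minimal Keller--Segel system
\begin{equation}\label{KS}
u_t-\Delta u+\nabla\cdot(u\nabla\psi)=0,\qquad -\Delta\psi=u,\qquad t>0,\ \ x\in\R^d,
\end{equation}
where $d\ge3$, the functions $u$ and $\psi$ are radial, and
\begin{equation}\label{data}
u(0)=u_0\in L^1(\R^d)\cap L^\infty(\R^d),\qquad u_0\ge0,\quad u_0\not\equiv0 .
\end{equation}
This problem has a unique classical solution on a maximal interval $(0,T)$. The solution is smooth and positive, it conserves mass, and $\|u(t)\|_\infty\to\infty$ as $t\to T$ if $T<\infty$, see \cite{GMS,CS}. The blowup is of \emph{type I} if $(T-t)\|u(t)\|_\infty$ is bounded, and of \emph{type II} otherwise. Only the origin can be singular (Lemma \ref{reg}), so the limits
\[
u_*(x)=\lim_{t\to T}u(t,x)\quad(x\ne0),\qquad
M_*=\lim_{r\to0}\,\lim_{t\to T}\frac1{\sigma_d}\int_{\{|x|<r\}}u(t,x)\dd x
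\]
exist, and $u(t)$ tends to the measure $u_*+\sigma_dM_*\delta_0$. Here $\sigma_d$ is the area of the unit sphere. Our aim is to find all the ways in which the singularity can form.

Three kinds of profiles appear in the answer. The first comes from the scaling $u\mapsto\lambda^2u(\lambda^2t,\lambda x)$, which leads to \emph{backward self-similar solutions}
\begin{equation}\label{ss}
\frac1{T-t}\,U\Big(\frac{x}{\sqrt{T-t}}\Big).
\end{equation}
The second is the \emph{regular steady state} $Q={\rm e}^\Psi$, where $\Psi$ is the radial solution of $-\Delta\Psi={\rm e}^\Psi$ with $\Psi(0)=0$. At infinity it is asymptotic to the Chandrasekhar solution $u_C(x)=2(d-2)|x|^{-2}$. The third is the thin \emph{shell}
\[
S_{m,R}(x)=\frac{m^2}{8R^{2d-2}}\cosh^{-2}\Big(\frac{m(|x|-R)}{4R^{d-1}}\Big),
\]
whose mass tends to $\sigma_dm$ as $R\to0$.

\begin{theorem}\label{main}
Let $d\ge3$, and let $u$ be a radial solution of \eqref{KS}--\eqref{data} with $T<\infty$. Then exactly one of the following holds as $t\to T$.
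\begin{enumerate}
\item[(I)] $M_*=0$, the blowup is of type I, and
\begin{equation}\label{convI}
(T-t)\,u\big(t,\sqrt{T-t}\,y\big)\to U(y)\quad\text{locally uniformly},
\end{equation}
where $U$ is the profile of a positive, bounded self-similar solution \eqref{ss}.
\item[(II)] $M_*=0$, $d\ge10$, $(T-t)u(t,0)\to\infty$, and along a sequence $t_n\to T$
\begin{equation}\label{convII}
\lambda_n^2\,u(t_n,\lambda_ny)\to Q(y),\qquad \lambda_n=u(t_n,0)^{-1/2},
\end{equation}
uniformly in $\R^d$.
\item[(III)] $M_*>0$, and there are finitely many numbers $m_1,\dots,m_k>0$ with sum $M_*$, and radii
\begin{equation}\label{radii}
R_j(t)=(1+o(1))\big(d\,c_j(T-t)\big)^{1/d},\qquad c_j=m_1+\dots+m_{j-1}+\tfrac12m_j,
\end{equation}
such that
\begin{equation}\label{convL1}
\Big\|u(t)-u_*-\sum_{j=1}^kS_{m_j,R_j(t)}\Big\|_{L^1(\R^d)}\to0
\end{equation}
and, for every $\eta>0$,
\begin{equation}\label{convLinf}
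(T-t)^{2-2/d}\sup_{|x|\ge\eta(T-t)^{1/d}}\Big|u(t,x)-\sum_{j=1}^kS_{m_j,R_j(t)}(x)\Big|\to0 .
\end{equation}
If $d\le9$, then \eqref{convLinf} holds also with $\eta=0$.
\end{enumerate}
\end{theorem}

In low dimensions, and in particular for $d=3$, only two blowup rates are therefore possible.

\begin{corollary}
Let $3\le d\le9$. A radial blowup is of type II if and only if it creates a Dirac mass, and in that case
\[
\lim_{t\to T}(T-t)^{2-2/d}\|u(t)\|_\infty=\max_{1\le j\le k}\frac{m_j^2}{8(d\,c_j)^{2-2/d}}.
\]
\end{corollary}

Solutions of kind (III) with $k=1$ were constructed in \cite{CGMN}. Our second result says that there is no restriction on the number of shells or on their masses.

\begin{theorem}\label{exist}
Let $d\ge3$, $k\ge1$ and $m_1,\dots,m_k>0$. There is a radial, nonnegative $u_0\in C_c^\infty(\R^d)$ whose solution blows up as in {\rm(III)} with exactly these $m_1,\dots,m_k$.
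\end{theorem}

\begin{remark}
Collot and Zhang \cite[Section 1.3]{CZ} conjectured that localized radial solutions have only four blowup patterns: a self-similar one, a flat one of type I, the concentration of $Q$, and one collapsing shell. The first two belong to case (I), the flat one having $U\equiv1$. By Theorem \ref{exist} this list is incomplete. By Theorem \ref{main} it becomes complete, in the sense stated there, once several shells are allowed. We do not determine the finer spatial scale when $U\equiv1$, and we obtain \eqref{convII} only along a sequence. Case (III) does not exclude a simultaneous massless singularity inside the innermost shell, which is then described by Proposition \ref{core}.
\end{remark}

Section \ref{sec:review} reviews earlier work and Section \ref{sec:ideas} explains the method. Basic estimates are collected in Section \ref{sec:est}, and our main tool, a comparison principle, is proved in Section \ref{sec:comp}. The cases $M_*=0$ and $M_*>0$ of Theorem \ref{main} are treated in Sections \ref{sec:nodirac} and \ref{sec:dirac}. Theorem \ref{exist} is proved in Section \ref{sec:exist}.

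\section{Review of other results on radial blowup}\label{sec:review}

System \eqref{KS} models the aggregation of cells attracted by a chemical which they secrete, and also the collapse of a cloud of self-gravitating Brownian particles. In both settings one wants to know whether a positive mass reaches a single point, and how. For $d=2$ radial blowup follows a single pattern, see \cite{Mi} and \cite{BC}.

For $d\ge3$, the Chandrasekhar solution sets the size of the data at which blowup begins. Radial data less concentrated than $u_C$ give global solutions \cite{BKP}, and Biler, Karch and Wakui \cite{BKW} showed that even the singular datum $\eps u_C$, $\eps<1$, is smoothed out by a forward self-similar solution. Sufficiently concentrated data blow up \cite{BZ}. We work with the same equation for the radial mass distribution as \cite{BKW}, on the other side of this threshold.

Many particular blowing up solutions are known. Self-similar profiles were found in \cite{HMV2,BCKSV,NWZ}, and their stability is studied in \cite{GS,CZ,LSZ}. Flat type I solutions exist for $d=3,4$ \cite{NNZ}, and solutions concentrating $Q$ exist for $d\ge11$ \cite{MS1,HQSW}. The collapsing shell was derived formally in \cite{HMV1} and studied numerically in \cite{BCKSV}. Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN} proved its existence and its stability under radial perturbations.

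The results on general solutions that we know of assume either radial monotonicity or the type I bound. Mizoguchi and Senba \cite{MS2} proved that radially decreasing solutions are of type I when $3\le d\le9$. The profiles of decreasing solutions are described in \cite{SW,BaZh,CS}. Giga, Mizoguchi and Senba \cite{GMS} proved \eqref{convI} for type I solutions, with a limit $U\ge0$ that is nonzero for decreasing data; see also \cite{CS}. The stable shell of \cite{CGMN} satisfies neither assumption.

\section{Comments on Theorem \ref{main} and ideas of its proof}\label{sec:ideas}

We write $\tau=T-t$, $r=|x|$, $\oM=\sigma_d^{-1}\|u_0\|_1$, and
\[
M(t,r)=\int_0^ru(t,\rho)\rho^{d-1}\dd\rho,\qquad w(t,r)=r^{-d}M(t,r).
\]
Thus $M$ is the radial mass distribution function of \cite{BKW} divided by $\sigma_d$, and
\begin{align}
M_t&=M_{rr}-\frac{d-1}rM_r+\frac{MM_r}{r^{d-1}},\label{eqM}\\
w_t&=w_{rr}+\frac{d+1}rw_r+rww_r+dw^2,\qquad u=dw+rw_r .\label{eqw}
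\end{align}
We regard $w$ as a smooth radial function on $\R^{d+2}$. In the variable $s=r^d/d$, equation \eqref{eqM} is a Burgers equation whose viscosity vanishes at the origin:
\begin{equation}\label{burgers}
M_t=\nu M_{ss}+MM_s,\qquad M_s=u,\qquad \nu=r^{2d-2}=(d\,s)^{2-2/d}.
\end{equation}
Shells are its viscous shocks, as was observed in \cite{HMV1,BCKSV,CGMN}.

Since $u>0$, we may take $z=M\in(0,\oM)$ as the independent variable. For $d=1$ this was done in \cite{CL}. Let $r(t,z)$ and $s(t,z)$ be the corresponding inverse functions, and put
\[
P(t,z)=r^{2d-2}u=r^{d-1}M_r .
\]
From $s_z=1/u$ and $s_t=-M_t/M_s$ we get
\begin{equation}\label{lag}
s_t=-z-P_z+2(d-1)r^{d-2},\qquad (r^{2-d})_z=-\frac{d-2}P,\qquad \frac uw=\frac{P}{z\,r^{d-2}} .
\end{equation}
We also have $(r^{2-d})_t=-(d-2)r^{2-2d}s_t$ and $r_z=r^{d-1}/P$. Equating the mixed derivatives of $r^{2-d}$ gives
\begin{equation}\label{eqP}
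P_t=\frac{P^2}{r^{2d-2}}(P_{zz}+1)-\frac{2(d-1)}{r^d}P(P_z+z)+\frac{2d(d-1)}{r^2}P .
\end{equation}
In these variables a shell that carries the mass between the levels $a$ and $b$ does not move. It is the parabola
\[
q_{a,b}(z)=\tfrac12(z-a)(b-z).
\]

Our main observation is that a parabola lying below $P$ stays below $P$, up to an error of order $\int r^{-2}\dd t$. Mass that falls into the origin has $r\asymp\tau^{1/d}$, so this integral converges precisely because $d>2$. Hence every peak of $u$ much higher than $\tau^{-1}+r^{-2}$ contains a fixed amount of mass that stays together until time $T$. This settles the case $M_*=0$ outside the region $r\lesssim\sqrt\tau$.

When $M_*>0$, the same principle shows that $P$ converges to finitely many parabolas, separated by intervals on which the limit is zero. Such an interval would be a layer of density $1/\tau$ that contracts to a point. It is a legitimate solution of the inviscid Burgers equation, and the viscosity acts on it only for a finite effective time. We exclude it by a unique continuation lemma for solutions with a bounded number of zeros.

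Below, $C$ and $c$ are positive constants, which may depend on the solution unless we say otherwise.

\section{Estimates of radial mass distribution function}\label{sec:est}

The first bound below is a blowup criterion in the spirit of \cite{BZ}.

\begin{lemma}
There is $C=C(d)$ such that for $0\le t_0\le t<T\le\infty$ and $r>0$
\begin{gather}
w(t,r)\le C\big(\tau^{-1}+r^{-2}\big),\label{univ}\\
M(t,2r)\ge\Big(1-\frac{2d(t-t_0)}{r^2}\Big)M(t_0,r).\label{heat}
\end{gather}
\end{lemma}

\begin{proof}
Fix $S>0$, and let $\phi=(1-s/S)^2$ and $y(t)=\int_0^SM\phi\dd s$. On $(0,S)$ we have $(\nu\phi)_{ss}\ge2\nu_s\phi_s\ge-CS^{1-2/d}|\phi_s|$. Moreover, $|\phi_s|\ge2\phi/S$ and $\int_0^S|\phi_s|\dd s=1$. By \eqref{burgers} and the Jensen inequality,
\[
y'\ge\int_0^S\Big(\frac{M^2}2-CS^{1-2/d}M\Big)|\phi_s|\dd s\ge\frac{y^2}{S^2}-C^2S^{2-4/d}.
\]
Since $y$ is finite on $[0,T)$, it follows that $y\le\max\{2CS^{2-2/d},2S^2/\tau\}$. As $y$ is at least $S/24$ times the value of $M$ at $s=S/2$, we obtain \eqref{univ}.

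The last term in \eqref{eqM} is nonnegative. Hence, as in \cite[Section 6]{BKW}, $M$ dominates the mass distribution function of ${\rm e}^{(t-t_0)\Delta}u(t_0)$. The Chebyshev inequality for the heat kernel gives \eqref{heat}.
\end{proof}

\begin{lemma}\label{reg}
Suppose that $T<\infty$, $\oM\le A$, and $|\partial_r^jM(0,r)|\le Ar^{-j(d-1)}$ for $j=1,2,3$ and $0<r\le2$. Then
\begin{equation}\label{equi}
P+|(P^2)_z|+r^{2d-2}|M_t|\le C(d,A)\qquad\text{for}\quad 0<t<T,\ \ 0<r\le1 .
\end{equation}
Moreover, $u$ is bounded outside each neighborhood of the origin, and extends to a smooth positive function on $(0,T]\times(\R^d\setminus\{0\})$.
\end{lemma}

\begin{proof}
For $\rho\le1$ let $\ell=\rho^{d-1}/2$. The function $\widetilde M(t,y)=M(\ell^2t,\rho+\ell y)$, $|y|<1$, is bounded by $A$ and solves
\[
\widetilde M_t=\widetilde M_{yy}+\big(\ell r^{1-d}\widetilde M-(d-1)\ell r^{-1}\big)\widetilde M_y,\qquad r=\rho+\ell y .
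\]
Its initial datum and the functions $\ell r^{1-d}$, $\ell r^{-1}$ are bounded in $C^3$, uniformly in $\rho$. Local parabolic estimates \cite{LSU} give $|M_r|\le Cr^{1-d}$ and $|M_{rr}|+|M_t|\le Cr^{2-2d}$. This is \eqref{equi}, because $PP_z=r^{2d-2}M_{rr}+(d-1)r^{d-2}P$. The last assertion follows from interior estimates for \eqref{eqM} and the strong maximum principle.
\end{proof}

Until the end of Section \ref{sec:dirac}, $u$ is a solution with $T<\infty$. After a small shift of time, it satisfies the assumptions of Lemma \ref{reg} with some $A$. Note that
\begin{equation}\label{lower}
\|w(t)\|_\infty\ge\frac1{d\tau}.
\end{equation}
Otherwise, comparison with a solution of $y'=dy^2$ would keep $w$ bounded, and then $u$ would be bounded by interior estimates for \eqref{eqw} and Lemma \ref{reg}.

We recall the zero number theorem. The first order term in it can be removed by multiplying $v$ by a positive function.

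\begin{lemma}[\cite{An,CP}]\label{sturm}
Let $v$ be a smooth radial solution of $v_t=\Delta v+\beta\,rv_r+Vv$ for $t_1\le t<t_2$ in a closed ball of radius $\rho$ in $\R^n$, with smooth radial $\beta,V$ and with $v(t,\rho)\ne0$. The number of zeros of $v(t,\cdot)$ in $[0,\rho]$ is nonincreasing and is finite for $t>t_1$. It drops at each $t>t_1$ at which there is a multiple zero, and a zero at $r=0$ is multiple. The same holds in an annulus if $v\ne0$ on its boundary.
\end{lemma}

In particular, a radial solution of such an equation in $\R^n$ that vanishes at the origin during an open time interval vanishes identically during that interval.

\begin{lemma}\label{zeros}
There is $r_0>0$ such that, for $t$ close to $T$, each of the functions
\[
\frac{w_r}r,\qquad w-\frac1{d\tau},\qquad w-\frac2{r^2},\qquad \tau w_t-w-\frac r2w_r
\]
has a constant finite number of zeros in $[0,r_0]$, and all of them are simple. The function $w(T,\cdot)$ is monotone near $r=0$.
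\end{lemma}

\begin{proof}
Each function solves an equation as in Lemma \ref{sturm}. For the first one, differentiate \eqref{eqw}, which gives $n=d+4$. The next two are differences of solutions of \eqref{eqw}. The last is $-\frac12\partial_\lambda$ of the family of solutions $\lambda^2w(T-\lambda^2\tau,\lambda r)$ at $\lambda=1$. For the third function we use annuli, as it is negative near $r=0$ on compact time intervals.

Since $u_*\in L^1$, there are arbitrarily large $r_0$ for which $u(T,r_0)/w(T,r_0)$ is arbitrarily small. As $rw_r=u-dw$ and $d>2$, none of the four functions vanishes at such an $r_0$ for $t$ near $T$, and Lemma \ref{sturm} applies. Finally, $w_r(T,\cdot)$ changes sign finitely often in $(0,r_0)$, being a limit of functions with a bounded number of zeros.
\end{proof}

\section{Comparison principle in the mass variable}\label{sec:comp}

\begin{theorem}[Comparison principle]\label{comp}
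Let $0<a<b<\oM$, and let $\gamma:[t_0,T)\to(0,1)$ be a nondecreasing $C^1$ function. If $P(t_0,\cdot)\ge\gamma(t_0)q_{a,b}$ on $[a,b]$, then
\[
P(t,z)\ge\gamma(t)\big(q_{a,b}(z)-E(t)\big)\qquad\text{on}\quad[t_0,T)\times[a,b],
\]
where
\[
E(t)=\int_{t_0}^t\frac1{\gamma(1-\gamma)}\max_{a\le z\le b}\Big(\frac{(d-1)b}{r}+\frac{r^{d-1}\gamma'}{2\gamma}\Big)^2\dd t' .
\]
\end{theorem}

\begin{proof}
For $\eta>0$ let $\underline P=\gamma\,(q_{a,b}-E-\eta(1+t-t_0))$. Then $\underline P<P$ for $t=t_0$ and for $z\in\{a,b\}$. At a first point of contact we would have
\[
P_{zz}+1\ge1-\gamma,\qquad P_z+z=\gamma\frac{a+b}2+(1-\gamma)z\le b,\qquad P_t\le\frac{\gamma'}\gamma P-\gamma(E'+\eta).
\]
Insert these in \eqref{eqP}, drop its last term, and maximize over $P$. This gives
\[
\gamma(E'+\eta)\le\Big(\frac{\gamma'}\gamma+\frac{2(d-1)b}{r^d}\Big)P-\frac{1-\gamma}{r^{2d-2}}P^2\le\gamma E',
\]
which is false. Now let $\eta\to0$.
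\end{proof}

We use it first to show that high peaks persist and fall into the origin. Put
\[
\omega=\tau^{-1}+r^{-2},\qquad\Theta=u/\omega .
\]

\begin{lemma}\label{peak}
Suppose that $\Theta(t_n,r_n)\to\infty$. One can change $r_n$ and $T-t_n$ by factors tending to $1$ so that, for large $n$, the numbers $z_n=M(t_n,r_n)$ satisfy
\[
0<z_n\le M_*,\qquad\inf_{t_n\le t<T}P(t,z_n)>0,\qquad w_r\big(t,r(t,z_n)\big)>0\quad\text{for}\ \ t_n\le t<T .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{reg}, $t_n\to T$ and $r_n\to0$. All constants in this proof are independent of $n$.

\emph{Step 1: choice of the points.} We use the doubling argument of \cite{PQS}. To a point $(t,r)$ associate the box
\[
\big\{(t',r'):\ 0\le t-t'\le\Theta^{-1/4}/\omega,\ \ |r'-r|\le\Theta^{-1/4}r\big\},
\]
with $\Theta$ and $\omega$ evaluated at $(t,r)$. Starting from $(t_n,r_n)$, move to a point of the current box where $\Theta$ is at least twice as large, as long as there is one. A move changes $\log r$ and $\log\tau$ by at most $C\Theta^{-1/4}$, so the total change is $o(1)$. The process stops, since $\Theta$ is locally bounded. Call the final point $(t_n,r_n)$ again, and let $K,\tau_n,\omega_n,\Theta_n$ be the values of $u,\tau,\omega,\Theta$ there. In its box $u\le3K$ and, by \eqref{univ}, $w\le C\omega_n=o(K)$.

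\emph{Step 2: width of the peak.} Let $X'=-Xw(t,X)$ with $X(t_n)=r_n$. Since $1/K=\Theta_n^{-1}/\omega_n$ and $K^{-1/2}\le\Theta_n^{-1/2}r_n$, the set
\[
0\le t_n-t\le1/K,\qquad|r-X(t)|\le K^{-1/2}
\]
lies in the box. Rescale it to a unit cylinder with the space variable $y=K^{1/2}(r-X(t))$. Then $\tilde u=u/K$ solves $\tilde u_t=\tilde u_{yy}+\beta\tilde u_y+\tilde u^2$, where
\[
\beta=K^{-1/2}\Big(\frac{d-1}r+rw(t,r)-Xw(t,X)\Big).
\]
This coefficient is bounded, because $|(rw)_r|=|u-(d-1)w|\le CK$. By the interior gradient estimate, $u(t_n,r)\ge K/2$ for $|r-r_n|\le cK^{-1/2}$. Hence, for $L=c'K^{1/2}r_n^{d-1}$ with a small constant $c'$,
\[
z_n\ge2L,\qquad M(t_n,2r_n)\ge z_n+2L,\qquad P(t_n,\cdot)\ge L^2\ \ \text{on}\ \ [a,b]:=[z_n-L,z_n+L].
\]
From $2L\le z_n\le Cr_n^d\omega_n$ we get $\Theta_n\le Cr_n^2\omega_n=C(1+r_n^2/\tau_n)$, so $r_n^2/\tau_n\to\infty$. Consequently
\begin{equation}\label{scales}
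z_n\le Cr_n^d/\tau_n,\qquad K\tau_n\to\infty,\qquad r_n^{d-2}=o(L).
\end{equation}

\emph{Step 3: persistence.} By \eqref{heat} and \eqref{scales}, $M(t,4r_n)\ge z_n+2L-Cr_n^{d-2}\ge b$ for $t\ge t_n$. Thus $r\le4r_n$ on $[t_n,T)\times[a,b]$. On this set $z\ge z_n/2\ge L\gg r^{d-2}$, so \eqref{univ} gives $r^d\ge cz_n\tau$. Theorem \ref{comp} with $\gamma=1/2$ applies, and
\[
E\le Cz_n^{2-2/d}\tau_n^{1-2/d}\le Cr_n^{2d-2}/\tau_n=o(L^2).
\]
Therefore $P(t,z_n)\ge L^2/8$ for $t_n\le t<T$. By \eqref{lag} and \eqref{scales}, along the curve $r=r(t,z_n)$ we have $u/w\ge cK\tau_n\ge2d$, and so $w_r>0$.

Finally, suppose that $z_n>M_*$ along a subsequence. Then $r(t,z_n)$ tends to some $\rho_n\in(0,4r_n]$ as $t\to T$, and $w_r(T,\rho_n)>0$. By Lemma \ref{zeros}, $w(T,\cdot)$ is nondecreasing, hence bounded, near $0$. This contradicts $w(T,\rho_n)\ge z_n(4r_n)^{-d}\ge r_n^{-2}\to\infty$.
\end{proof}

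\section{Blowup without a Dirac mass}\label{sec:nodirac}

The next proposition concerns the region $r\lesssim\sqrt\tau$ and holds for every value of $M_*$. Its proof adapts the intersection arguments of \cite{MM,MS2,GMS,CS}.

\begin{proposition}\label{core}
The limit $\alpha=\lim_{t\to T}\tau u(t,0)\in[0,\infty]$ exists.
\begin{enumerate}
\item[(a)] If $\alpha<\infty$, then
\begin{equation}\label{inner}
u\le C\big(\tau^{-1}+r^2\tau^{-2}\big),
\end{equation}
and \eqref{convI} holds with a self-similar profile $U$. This profile is positive if $\alpha>0$ and is zero if $\alpha=0$.
\item[(b)] If $\alpha=\infty$, then $d\ge10$, and \eqref{convII} holds locally uniformly along a sequence $t_n\to T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h(t)=u(t,0)=d\,w(t,0)$. At $r=0$ the last function in Lemma \ref{zeros} equals $(\tau h)'/d$, and it does not vanish for $t$ near $T$. So $\tau h$ is eventually monotone.

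Let $K(t)=\max_{t'\le t}\|w(t')\|_\infty$. We claim that
\begin{equation}\label{Kh}
K(t)\le C\Big(\tau^{-1}+\max_{t'\le t}h(t')\Big).
\end{equation}
If not, there are $t_n\to T$ and $r_n$ with $K_n:=K(t_n)=w(t_n,r_n)$, $(T-t_n)K_n\to\infty$ and $h(t_n)/K_n\to0$. By \eqref{univ}, $K_nr_n^2$ is bounded. A subsequence of $K_n^{-1}w(t_n+t/K_n,K_n^{-1/2}r)$ converges to a solution $0\le W\le1$ of \eqref{eqw} for $t\le0$, with $W(0,0)=0$ and $\max W(0,\cdot)=1$. This violates the strong maximum principle.

(a) By \eqref{Kh}, $w\le C/\tau$. The interior gradient estimate for \eqref{eqw}, on a cylinder of radius $\ell=\tau/(r+\sqrt\tau)$, gives $|w_r|\le C/(\tau\ell)$, and \eqref{inner} follows. The bounded function $W(\theta,y)=\tau w(t,\sqrt\tau\,y)$, $\theta=-\log\tau$, solves the autonomous equation
\[
W_\theta=W_{yy}+\Big(\frac{d+1}y-\frac y2+yW\Big)W_y-W+dW^2 .
\]
Every limit $W_\infty$ of its time translates satisfies $W_\infty(\theta,0)\equiv\alpha/d$. By the remark after Lemma \ref{sturm}, $\partial_\theta W_\infty\equiv0$. A regular stationary solution is determined by its value at $0$, so the limit is unique, and it is zero if $\alpha=0$. The convergence holds in $C^1_{\rm loc}$, which gives \eqref{convI}. For $\alpha>0$, the profile is positive by the strong maximum principle.

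(b) Now $h$ is eventually increasing, $K\le Ch$, and $1/h=o(\tau)$. There are $t_n\to T$ with $h(t_n+1/h(t_n))/h(t_n)\to1$. Indeed, otherwise $h$ grows geometrically along the iterates of the map $t\mapsto t+1/h(t)$. These iterates then tend to $T$, and summing the steps gives $\tau\le C/h$, which is false.

With $\lambda_n=h(t_n)^{-1/2}$, a subsequence of $\lambda_n^2w(t_n+\lambda_n^2t,\lambda_nr)$ converges in $C^2_{\rm loc}$ to a bounded solution $W$ of \eqref{eqw} for $t<1$. It satisfies $W(t,0)=1/d$ for $0\le t<1$. As before, $W_t\equiv0$ for these $t$, so $W=-\Psi_r/r$, and \eqref{convII} follows. For $3\le d\le9$, the function $\Psi-\log u_C$ changes sign infinitely often \cite{JL}. So does its derivative $-r(W-2/r^2)$, contrary to Lemma \ref{zeros}.
\end{proof}

\begin{proposition}\label{nodirac}
If $M_*=0$, then {\rm(I)} or {\rm(II)} holds.
\end{proposition}

\begin{proof}
By Lemma \ref{peak}, $u\le C(\tau^{-1}+r^{-2})$. If $\alpha=\infty$, this bound makes the convergence in Proposition \ref{core}(b) uniform, and we have (II). If $\alpha<\infty$, it gives $u\le C/\tau$ when combined with \eqref{inner}. It remains to exclude $\alpha=0$.

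Suppose that $\alpha=0$, and take $t$ near $T$. By \eqref{lower} and Lemma \ref{zeros}, $w-1/(d\tau)$ has a first zero $s=\bar s(t)>0$, which depends continuously on $t$. Put
\[
G(t,s)=\int_0^sM\dd s'-\frac{s^2}{4\tau},\qquad g(t)=\min_{0\le s\le\bar s(t)}G(t,s).
\]
We have $G<0$ for small $s>0$, and $G_s>0$ at $\bar s$. So $g<0$, and the minimum is attained at an interior point, where $M=s/(2\tau)$. There $\tau w=1/(2d)$, which forces $r^2/\tau\to\infty$ because $U=0$. Integrating \eqref{burgers} and using $\nu_s\ge0$, we find at this point
\[
G_t\le\nu u+\frac{M^2}2-\frac{s^2}{4\tau^2}\le\frac{s^2}{\tau^2}\Big(\frac{C\tau}{r^2}-\frac18\Big)<0 .
\]
Hence $g$ is decreasing, and $g\le-c$. At the minimum point we then have $s^2\ge4c\tau$, so $M\ge\sqrt{c/\tau}$. This contradicts $M\le\oM$.
\end{proof}

\section{Resolution of a Dirac mass into shells}\label{sec:dirac}

In this section $M_*>0$. Since $M(T,1)>M_*$, estimate \eqref{equi} shows that for $t$ near $T$ the functions $P(t,\cdot)$ are bounded and equicontinuous on a fixed interval $[0,M_*+\eta]$. Define
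\[
\Omega=\Big\{z\in(0,M_*):\ \limsup_{t\to T}P(t,z)>0\Big\}.
\]

\begin{lemma}\label{limit}
The set $\Omega$ is a finite union of open intervals. As $t\to T$, the function $P(t,\cdot)$ converges uniformly on $[0,M_*]$ to the function $P_*$ that equals $q_{a,b}$ on each component $(a,b)$ of $\Omega$ and vanishes elsewhere. Moreover,
\begin{equation}\label{speed}
\frac{s(t,z)}\tau\to\begin{cases}\frac{a+b}2&\text{on a component $(a,b)$ of $\Omega$},\\ z&\text{on }(0,M_*)\setminus\overline\Omega .\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
For $z<M_*$ we have $r(t,z)\to0$. Integrating the first equation in \eqref{lag} over $(t,T)\times(0,z)$, we get
\begin{equation}\label{Phi}
\frac1\tau\int_0^zs(t,z')\dd z'=\frac{z^2}2+\frac1\tau\int_t^TP(t',z)\dd t'+o(1).
\end{equation}
As $s$ increases with $z$, this gives $s\le C\tau$ on compact subsets of $(0,M_*)$. On such sets $s\ge c\tau$ by \eqref{univ}. Thus $r\asymp\tau^{1/d}$ there.

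\emph{Lower bound.} We claim that for $[a,b]\subset(0,M_*)$
\begin{equation}\label{relax}
\limsup_{t\to T}\,\min_{[a,b]}P(t,\cdot)>0\quad\Longrightarrow\quad P\ge q_{a,b}-o(1)\ \text{ uniformly on }[a,b].
\end{equation}
Indeed, $P(t_n,\cdot)\ge\gamma_0q_{a,b}$ for some $\gamma_0\in(0,1)$ and $t_n\to T$. Given $\gamma_1\in(\gamma_0,1)$, let $\gamma$ increase from $\gamma_0$ to $\gamma_1$ on $[t_n,T)$ with $\gamma'/\gamma\le1/\tau$. In Theorem \ref{comp} we then have $E\le C\int_{t_n}^T\tau^{-2/d}\dd t$, with $C$ independent of $n$. Letting $n\to\infty$ and then $\gamma_1\to1$ proves \eqref{relax}.

By equicontinuity, \eqref{relax} applies to a small interval around any point of $\Omega$. So $\Omega$ is open, and $P$ is eventually bounded away from zero on each compact subset of $\Omega$. Applying \eqref{relax} again, we obtain $\liminf P\ge q_{a,b}$ on each component $(a,b)$.

\emph{Upper bound.} We have $P\to0$ on $[0,M_*]\setminus\Omega$. Only the point $z=M_*$ needs a comment. Since $u_*\in L^1$, there are $\rho_n\to0$ with $\rho_n^{2d-2}u(T,\rho_n)\to0$. As $M(T,\rho_n)\to M_*$, equicontinuity gives $P(t,M_*)\to0$.

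Let $(a,b)$ be a component of $\Omega$, and let $\delta>0$. Choose $[a',b']\subset(a,b)$ so that $P<\delta$ on $[a,a']\cup[b',b]$ for $t$ near $T$. On $[t_1,T)\times[a',b']$ we compare $P$ with
\[
\overline P=(1+\delta)q_{a,b}+\delta+C_0\frac{\tau}{T-t_1},
\]
where $C_0$ is an upper bound for $P$. At a first point of contact, $P\ge\delta$, $|P_z|\le C$ and $P_{zz}+1\le-\delta$. If $t_1$ is close enough to $T$, then \eqref{eqP} gives
\[
P_t\le-\delta^3r^{2-2d}+Cr^{-d}\le-c(T-t_1)^{-2+2/d}<\overline P_t,
\]
which is impossible. Hence $\limsup P\le q_{a,b}$. So $P\to P_*$ pointwise, and uniformly by equicontinuity.

By \eqref{Phi}, the convex functions $\tau^{-1}\int_0^zs\dd z'$ converge to $z^2/2+P_*$. Their derivatives converge wherever the limit is differentiable, which is \eqref{speed}. On a component $(a,b)$ we get $d\tau w=\tau z/s\to2z/(a+b)$. Thus $w-1/(d\tau)$ eventually passes from negative to positive values within each component. By Lemma \ref{zeros}, there are finitely many components.
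\end{proof}

To show that $\overline\Omega=[0,M_*]$, we need a unique continuation property at the final time for a potential of critical size.

\begin{lemma}\label{uc}
Let $v$ be a smooth solution of $v_t=v_{xx}+Vv$ in $(-1,0)\times[-5,5]$, where $v$ and $v_x$ are bounded and $0\le V\le C/|t|$. Suppose that each $v(t,\cdot)$ has at most $k$ zeros, and that $v(t,\cdot)\to v_*$ uniformly as $t\to0$. If $v_*=0$ on $[-1,0]$, then $v_*(1)=0$.
\end{lemma}

\begin{proof}
Suppose that $v_*(1)\ne0$. Take $\chi\in C_c^\infty(-5,5)$ equal to $1$ on $[-4,4]$, and $x_0\in(-1,0)$ to be chosen later. For large $\theta$ put
\[
F(\theta,y)=(\chi v)\big(-{\rm e}^{-\theta},\,x_0+{\rm e}^{-\theta/2}y\big).
\]
Then $F_\theta=\mathcal LF+\widetilde VF+g$, where $\mathcal L=\partial_y^2-\frac y2\partial_y$ and $0\le\widetilde V\le C$. The error $g$ is bounded and is supported in $\{|y|\ge3{\rm e}^{\theta/2}\}$. We work in $L^2(\mu)$ with ${\rm d}\mu=(4\pi)^{-1/2}{\rm e}^{-y^2/4}\dd y$, where $\mathcal L$ is symmetric.

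\emph{Step 1: a lower bound.} We use the frequency function of Poon \cite{Po}. Since $v_*(1)\ne0$, we have $|F|\ge c$ on an interval of length one inside $[0,2{\rm e}^{\theta/2}]$. So $\|F\|^2\ge c\exp(-{\rm e}^\theta)$, whereas $\|g\|^2\le C\exp(-\frac94{\rm e}^\theta)$. Hence $f=\widetilde VF+g$ satisfies $\|f\|\le C\|F\|$. For $\mathcal N=\|F_y\|^2/\|F\|^2$, the function $D=\mathcal LF+\mathcal NF$ is orthogonal to $F$, and
\[
\mathcal N'=-\frac{2\|D\|^2+2\langle D,f\rangle}{\|F\|^2}\le\frac{\|f\|^2}{2\|F\|^2}\le C,\qquad(\log\|F\|)'\ge-\mathcal N-C .
\]
Since $F$ is bounded, we conclude that for large $\theta$
\begin{equation}\label{quasi}
A(\theta):=\int|F|\dd\mu\ge c\|F\|^2\ge{\rm e}^{-C\theta^2}.
\end{equation}

\emph{Step 2: choice of $x_0$.} Let $\mathcal B(x_0)$ be the set of $\theta\ge1$ for which $v(-{\rm e}^{-\theta},\cdot)$ has a zero within distance $\theta^2{\rm e}^{-\theta/2}$ of $x_0$. By the Fubini theorem,
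\[
\int_{-1}^0|\mathcal B(x_0)|\dd x_0\le2k\int_1^\infty\theta^2{\rm e}^{-\theta/2}\dd\theta<\infty .
\]
We fix $x_0$ so that $\mathcal B=\mathcal B(x_0)$ has finite measure.

\emph{Step 3: conclusion.} Let $a(\theta)=\int F\dd\mu$, so that $a'=\int(\widetilde VF+g)\dd\mu$. By \eqref{quasi}, for large $\theta$,
\[
\int|g|\dd\mu+\int_{\{|y|>\theta^2\}}|F|\dd\mu\le{\rm e}^{-\theta}A .
\]
Thus $|a'|\le CA$ and, by the Kato inequality, $A'\le CA$. For $\theta\notin\mathcal B$, the function $F$ has one sign on $\{|y|\le\theta^2\}$. As $\widetilde V\ge0$, this gives
\[
|a|\ge A/2\quad\text{and}\quad|a|'\ge-C{\rm e}^{-\theta}A\qquad\text{for large }\theta\notin\mathcal B .
\]
Fix a small $\eta>0$. For every large $\theta$ there is $\theta'\in[\theta-\eta,\theta]\setminus\mathcal B$, and so
\[
|a(\theta)|\ge\big(\tfrac12-C\eta{\rm e}^{C\eta}\big)A(\theta')\ge\tfrac14A(\theta)>0 .
\]
It follows that $(\log|a|)'\ge-C{\bf 1}_{\mathcal B}-C{\rm e}^{-\theta}$. The right hand side is integrable, so $a$ does not tend to zero. But $a(\theta)\to v_*(x_0)=0$.
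\end{proof}

\begin{lemma}\label{nogap}
We have $\overline\Omega=[0,M_*]$.
\end{lemma}

\begin{proof}
Otherwise, let $(a,b)$ be a component of $(0,M_*)\setminus\overline\Omega$. If $b<M_*$, then $\Omega$ has a component $(b,b')$, and we put $\bar\xi=(b+b')/2$. If $b=M_*$, we put $\bar\xi=\infty$. Let $\xi=s/\tau$. By \eqref{speed}, the definition of $M_*$ and the monotonicity of $M$,
\begin{equation}\label{corner}
M\to\min\{\xi,b\}\qquad\text{locally uniformly for }\xi\in(a,\bar\xi).
\end{equation}
Fix $a<\xi_1<b<\xi_2<\bar\xi$.

\emph{Step 1: $\tau u$ is bounded for $\xi_1\le\xi\le\xi_2$.} In this region $\tau\omega\to1$. If the claim fails, Lemma \ref{peak} gives points $(t_n,r_n)$ with $z_n\le M_*$ and $P_*(z_n)>0$, that is, $z_n\in\Omega$. By \eqref{corner}, the limit points of $z_n$ lie in $[\xi_1,b]$. Hence $b<M_*$ and $b<z_n<\bar\xi$ for large $n$.

Fix a large $n$, and consider the curves $r(t,z_n)<r(t,\bar\xi)$ for $t\ge t_n$. We have $w_r>0$ on the first by Lemma \ref{peak}. We also have $w_r>0$ on the second, because $u/w\to\infty$ there by \eqref{lag}. Since all zeros of $w_r$ are simple, their number between the two curves is constant. For $t$ close to $T$ this number is zero, as $u/w\to\infty$ uniformly on $[z_n,\bar\xi]\subset\Omega$.

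On the other hand, let $\xi_2<\xi_3<\xi_4<\bar\xi$ be independent of $n$. By \eqref{speed}, at time $t_n$ the points $\xi=\xi_3$ and $\xi=\xi_4$ lie between the curves. By \eqref{corner}, the values of $d\tau w=M/\xi$ at these points are close to $b/\xi_3$ and $b/\xi_4$. So $w_r<0$ somewhere between the curves, a contradiction.

\emph{Step 2: unique continuation.} Let $N=M-s/\tau=r^d(w-1/(d\tau))$. It has a bounded number of zeros by Lemma \ref{zeros}. By \eqref{burgers}, its time derivative at fixed $\xi$ equals $\nu N_{ss}+uN$. In the variables $x=r\tau^{-1/d}$ and $t'=-\frac d{d-2}\tau^{1-2/d}$, this reads
\[
N_{t'}=N_{xx}-\frac{d-1}xN_x+\tau^{2/d}u\,N .
\]
Thus $v={\rm e}^{Bt'}x^{-(d-1)/2}N$ solves $v_{t'}=v_{xx}+Vv$ with
\[
V=B-\frac{d^2-1}{4x^2}+\tau^{2/d}u .
\]
Let $\xi=x^d/d$ range over $[\xi_1,\xi_2]$, and take a large constant $B$. By Step 1, $0\le V\le C/|t'|$, and $N_x=x^{d-1}(\tau u-1)$ is bounded. By \eqref{corner}, $v$ converges uniformly to $-x^{-(d-1)/2}(\xi-b)_+$ as $t'\to0$. After a translation and a parabolic rescaling around $x=(db)^{1/d}$, this contradicts Lemma \ref{uc}.
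\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The three cases exclude each other, and Proposition \ref{nodirac} covers $M_*=0$. Let $M_*>0$. By Lemmas \ref{limit} and \ref{nogap}, the components of $\Omega$ are intervals $(Z_{j-1},Z_j)$ with $0=Z_0<\dots<Z_k=M_*$. Put $m_j=Z_j-Z_{j-1}$. Then $c_j$ is the midpoint of the $j$th interval, and $R_j(t)=r(t,c_j)$ satisfies \eqref{radii} by \eqref{speed}.

The function $\mathcal M(y)=M(t,R_j+R_j^{d-1}y)$ solves
\[
\mathcal M'=(1+R_j^{d-2}y)^{1-d}P(t,\mathcal M),\qquad\mathcal M(0)=c_j .
\]
By Lemma \ref{limit}, it converges in $C^1_{\rm loc}(\R)$ to the solution $c_j+\frac{m_j}2\tanh\frac{m_jy}4$ of $\mathcal M'=q_{Z_{j-1},Z_j}(\mathcal M)$. Hence, for each $Y>0$,
\[
R_j^{2d-2}\big(u-S_{m_j,R_j}\big)\to0\quad\text{uniformly on}\quad A_j=\big\{\big||x|-R_j\big|\le YR_j^{d-1}\big\}.
\]
The annuli $A_j$ are eventually disjoint and have volume $O(R_j^{2d-2})$, so $u-S_{m_j,R_j}\to0$ in $L^1(A_j)$. Also, $u\to u_*$ uniformly on $\{1/Y\le|x|\le Y\}$. By \eqref{heat} no mass escapes to infinity, so $\|u(t)\|_1=\|u_*\|_1+\sigma_dM_*$. For large $Y$, these $k+1$ sets therefore carry all but an arbitrarily small part of the mass of $u(t)$ and of $u_*+\sum_jS_{m_j,R_j}$. This proves \eqref{convL1}.

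For \eqref{convLinf}, it remains to see that $\tau^{2-2/d}u$ is small outside the annuli when $Y$ is large and $t$ is close to $T$. For $r\ge Y\tau^{1/d}$, this follows from Lemma \ref{reg}. If $\eta\tau^{1/d}\le r\le Y\tau^{1/d}$ and $x\notin\bigcup_jA_j$, then $M$ is close to one of the $Z_j$. So $P$ is small by equicontinuity, and $\tau^{2-2/d}u\le\eta^{2-2d}P$.

If $d\le9$, then $\alpha<\infty$ by Proposition \ref{core}. Estimate \eqref{inner} gives $\tau^{2-2/d}u\le C\eta^2+o(1)$ for $r\le\eta\tau^{1/d}$, and \eqref{convLinf} follows with $\eta=0$.
\end{proof}

\section{Existence of solutions with prescribed shells}\label{sec:exist}

We start from $k$ thin layers. Their positions are adjusted so that no two of them merge before the blowup, and their masses so that the limiting masses are the given ones. The adjustment is made by a shooting argument of Wa\.zewski type.

\begin{proof}[Proof of Theorem \ref{exist}]
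Let $Z_j^\circ=m_1+\dots+m_j$, let $c_j$ be as in \eqref{radii}, and put $c_0=0$. We choose first a small $\delta>0$ and then a small $\eps>0$. Constants depend only on $d$ and the $m_j$ unless indicated, and $o(1)$ refers to $\eps\to0$. The parameter $p=(\zeta,\lambda)$ ranges over $D\times B$, where
\[
D=\{\zeta\in\R^k:\ \max_j|\zeta_j-Z_j^\circ|\le\delta\},\qquad B=\Big\{\lambda\in\R^k:\ \sum_j\lambda_j=0,\ |\lambda|\le\tfrac12\Big\}.
\]
Fix a smooth function $\chi$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, such that $\chi'$ is even and is strictly decreasing on $[0,1]$. With $\zeta_0=0$, define $u_0\in C_c^\infty(\R^d)$ by
\[
M|_{t=0}=\sum_{j=1}^k(\zeta_j-\zeta_{j-1})\,\chi\Big(\frac{s-s_j}{\eps^{2-2/d}}\Big),\qquad s_j=\eps\sum_{i=1}^j(c_i-c_{i-1})(1+\lambda_i).
\]
The $k$ layers are disjoint, and Lemma \ref{reg} applies with $A$ independent of $\delta,\eps,p$. Before the blowup time, the solution depends continuously on $p$.

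Let $I_j=[\zeta_{j-1}+\delta,\zeta_j-\delta]$, let $X_j(t)$ be the mean value of $s(t,\cdot)$ over $I_j$, and put $X_0=0$. By the symmetry of $\chi$, we have $X_j(0)=s_j$.

\emph{Step 1: the layers stay thin.} Estimate \eqref{univ} at $t=0$, $s=2s_k$ gives $T\le C\eps$. For $\delta/2\le z\le\zeta_k-\delta/2$, estimate \eqref{heat} then gives $r\le C\eps^{1/d}$, and \eqref{univ} gives $r^d\ge c\delta\tau$. Initially, $P\ge c(\delta)$ on $[\zeta_{j-1}+\delta/2,\zeta_j-\delta/2]$. We apply Theorem \ref{comp} on this interval with a constant $\gamma=\gamma(\delta)$. Since $E\le C(\delta)\eps^{1-2/d}$, we get
\begin{equation}\label{thin}
P\ge c(\delta)\quad\text{and}\quad s=(1+o(1))X_j\qquad\text{on}\quad[0,T)\times I_j .
\end{equation}
The second relation follows from the first. Indeed, by \eqref{lag} the function $r^{2-d}$ varies by at most $C(\delta)$ on $I_j$, while $r^{2-d}\ge c\eps^{-1+2/d}$.

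\emph{Step 2: motion of the layers.} Put
\[
g_j=\frac{X_j-X_{j-1}}{c_j-c_{j-1}}>0,\qquad\bar g=\frac1k\sum_{j=1}^kg_j,\qquad\Lambda(t)=\Big(\frac{g_j}{\bar g}-1\Big)_{j=1}^k ,
\]
so that $\Lambda(0)=\lambda$. Consider a time at which $|\Lambda|\le3/4$. Then $X_{j+1}\ge(1+c)X_j$. By \eqref{thin}, $r^{2-d}$ drops by at least $c\eps^{-1+2/d}$ across each interval $[\zeta_j-\delta,\zeta_j+\delta]$ with $1\le j<k$. The same is true across $[\zeta_k-\delta,M(t,1)]$. By \eqref{lag}, $P=o(1)$ at some point of each of these intervals. Since also $P(t,0)=0$, estimate \eqref{equi} gives $P\le C\sqrt\delta$ at the endpoints of all the $I_j$. Averaging the first equation in \eqref{lag} over $I_j$, we obtain
\begin{equation}\label{ode}
X_j'=-c_j+O(\sqrt\delta),\qquad g_j'=-1+O(\sqrt\delta),\qquad\bar g\,\Lambda'=\Lambda+O(\sqrt\delta).
\end{equation}
Thus $|\Lambda|'>0$ whenever $|\Lambda|=1/2$.

Let $\mathcal T$ be the set of $p$ for which $|\Lambda|<1/2$ on $[0,T)$. For $p\notin\mathcal T$, let $t_p$ be the first time at which $|\Lambda|=1/2$. By transversality, $\mathcal T$ is closed and $p\mapsto\Lambda(t_p)$ is continuous on its complement.

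\emph{Step 3: for $p\in\mathcal T$ there are exactly $k$ shells.} Let $X=X_1/2$. By \eqref{thin}, $M\le\delta$ at $s=X(t)$, and by \eqref{ode}, $X'\le-\delta$. So $\delta/(dX)$ is a supersolution of \eqref{eqw} that dominates $w$ on the parabolic boundary of $\{s\le X(t)\}$. Together with $M\le\zeta_k$, this gives $w\le C/X$ everywhere. By \eqref{lower}, $X\to0$ as $t\to T$. Since $|\Lambda|<1/2$, all the $X_j$ tend to zero, and \eqref{ode} yields
\begin{equation}\label{Xj}
X_j=\big(c_j+O(\sqrt\delta)\big)\tau .
\end{equation}
Hence $\zeta_k-\delta\le M_*\le\zeta_k$, and we are in case (III). By \eqref{thin}, each $I_j$ lies in a component of $\Omega$. By \eqref{speed} and \eqref{Xj}, these $k$ components are distinct.

There are no other components. Indeed, at $t=0$ the function $M_s-1/T$ has at most $2k$ zeros, and by the Rolle theorem so does $w-1/(dT)$. By Lemma \ref{sturm}, the function $w-1/(d\tau)$, which is negative for large $r$, never has more than $2k$ zeros. On the other hand, $k+1$ components would produce at least $2k+2$ zeros, by the end of the proof of Lemma \ref{limit}. So the components are $(Z_{j-1}(p),Z_j(p))$, $1\le j\le k$, with $Z_0(p)=0$ and $|Z_j(p)-\zeta_j|\le\delta$.

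\emph{Step 4: the map $Z=(Z_1,\dots,Z_k)$ is continuous on $\mathcal T$.} Let $p_n\to p$ in $\mathcal T$. By \eqref{Xj} and continuous dependence, for each $t_1<T(p)$ and large $n$ we have $0<T(p_n)-t_1\le C(T(p)-t_1)$. Thus $T(p_n)\to T(p)$. By the bound on $M_t$ in \eqref{equi}, the final values $M(T,r)$ converge for each $r\in(0,1]$. Since $Z_k=\inf_rM(T,r)$, we get $\limsup Z_k(p_n)\le Z_k(p)$.

Next let $Z_{j-1}(p)<a<a'<c_j<b'<b<Z_j(p)$. By Lemma \ref{limit}, if $t_1$ is close to $T(p)$ and $n$ is large, the solution with parameter $p_n$ satisfies $P(t_1,\cdot)\ge\frac12q_{a,b}$ on $[a,b]$. By \eqref{univ}, $r^{-2}\le C(a)(1+\tau^{-2/d})$ for $z\ge a$. So Theorem \ref{comp} applies with $\gamma=1/2$ and $E\le C(a)(T(p)-t_1)^{1-2/d}$. For $t_1$ close enough to $T(p)$, this keeps $P$ bounded away from zero on $[t_1,T(p_n))\times[a',b']$. Therefore $[a',b']$ contains none of the points $Z_i(p_n)$. Since $c_j\in I_j$, we conclude that $Z_{j-1}(p_n)<a'$ and $Z_j(p_n)>b'$. As $j$, $a'$ and $b'$ are arbitrary, $Z(p_n)\to Z(p)$.

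\emph{Step 5: a fixed point.} By the Tietze theorem, $Z$ extends continuously to $D\times B$ with $|Z_j(p)-\zeta_j|\le\delta$. Define a continuous map $G$ by
\[
G=0\ \ \text{on }\mathcal T,\qquad G(p)=\min\{1,\operatorname{dist}(p,\mathcal T)\}\,\Lambda(t_p)\ \ \text{for }p\notin\mathcal T .
\]
(If $\mathcal T$ were empty, we would take $Z=\zeta$ and $\operatorname{dist}=\infty$.) Let $\Pi$ be the nearest point projection onto $B$. By the Brouwer theorem, the map
\[
p=(\zeta,\lambda)\longmapsto\big(Z^\circ+\zeta-Z(p),\ \Pi(\lambda-G(p))\big)
\]
of $D\times B$ into itself has a fixed point $p$, and there $Z(p)=Z^\circ$.

If $|\lambda|=1/2$, then $t_p=0$ and $G(p)=\kappa\lambda$ with $0<\kappa\le1$, so $\Pi(\lambda-G(p))\ne\lambda$. Hence $|\lambda|<1/2$, which forces $G(p)=0$, that is, $p\in\mathcal T$. By Step 3, the corresponding solution has exactly $k$ shells, with $Z_j(p)-Z_{j-1}(p)=m_j$.
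\end{proof}

\end{document}
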